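# Connected spherical subgroups of reductive groups in odd characteristic

Claude

*Autonomous unpublished manuscript*

**Abstract.** Knop and Röhrle classified the connected reductive spherical subgroups of reductive groups in positive characteristic. We classify all connected spherical subgroups, reductive or not, in characteristic $p\geqslant5$, and in characteristic $3$ when there is no factor of type $\mathsf G_2$. The answer is a version of Luna's spherical systems, in which the conditions found by Knop are completed by one integrality axiom. The subgroups that do not come from characteristic zero are constructed by folding spherical subgroups of a power of the group along the Frobenius morphism.

## 1. Introduction

Let $G$ be a connected reductive group over an algebraically closed field $k$ of characteristic $p$, with Borel subgroup $B$. A closed subgroup $H$ is *spherical* if $G/H$ contains an open $B$-orbit. This paper classifies the connected spherical subgroups of $G$ under the hypothesis
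$$p\neq2,\quad\text{and }p\neq3\text{ if }G\text{ has a simple factor of type }\mathsf G_2.\tag{$*$}$$

In characteristic zero, spherical subgroups are classified by combinatorial data introduced by Luna [Lu]. Losev [Lo] proved uniqueness, and Bravi and Pezzini [BP] completed the proof of existence; see also [CF].

In positive characteristic, Knop and Röhrle determined the reductive spherical subgroups [KR1, KR2], and Knop those of rank one [Kn4]. Under $(*)$, all of these come from characteristic zero up to isogeny. General spherical subgroups do not. Already $\mathrm{SL}(3)$ contains infinitely many non-isogenous ones, with unipotent radicals
$$\left\{\begin{pmatrix}1&x&y\\&1&x^q\\&&1\end{pmatrix}\right\},\qquad q=p,p^2,\dots$$
This example is from [Kn3]. There Knop proposed a preliminary notion of a $p$-spherical system, in the hope that it would describe spherical varieties for $p\ne2,3$. He pointed out that further axioms, bounding certain denominators, had yet to be found.

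We find the missing axiom and show that every system satisfying it occurs. The combinatorial objects, called *$p$-data*, are given in Definition 2.1. The datum of a subgroup is defined in §2.2.

**Theorem 1.1.** *Assume $p>0$ and $(*)$. Sending a subgroup to its datum is a bijection from the conjugacy classes of connected spherical subgroups of $G$ onto the $p$-data of $G$.*

**Corollary 1.2.** *Assume $p>0$ and $(*)$.*

1. *Every connected spherical subgroup is conjugate to one defined over $\mathbb F_p$.*
2. *For a fixed Dynkin diagram, the classification of connected spherical subgroups of finite index in their normalizers is the same for any two primes $p,\ell$ satisfying $(*)$. The bijection replaces each twisting parameter $p^a$ by $\ell^a$.*

The main point is existence, for which reduction modulo $p$ is not enough. We replace the powers of $p$ in a datum by powers of a variable, and read this variable as the cyclic shift of $G^n$. The result is an ordinary spherical system for $G^n$. We realize it in characteristic zero and reduce modulo $p$. The desired subgroup is then cut out by the map $g\mapsto(g,Fg,F^2g,\dots)$, where $F$ is the Frobenius morphism.

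This is done in Section 3. Section 4 shows that the axioms are necessary. Section 5 proves conjugacy, by an induction which starts from the classification of Knop and Röhrle.

We do not classify disconnected or non-reduced subgroups. Without $(*)$ the theorem fails as stated, since exceptional isogenies produce further spherical roots [Kn4].

## 2. Preliminaries

### 2.1. Notation and axioms

Subgroups are closed and reduced, and $(*)$ is always assumed. In this section we allow $p=0$. In that case $p^{\mathbb Z}$ means $\{1\}$ and $\mathbb Z[1/p]$ means $\mathbb Z$.

Central isogenies do not affect the problem, so we take $G$ to be the product of a torus and a simply connected group. Then $k[G]$ is factorial. Fix a maximal torus $T\subseteq B$, with character group $X(T)$ and simple roots $S$, and a Weyl group invariant scalar product. We write $B^-$ for the opposite Borel subgroup, $P_\alpha$ for the minimal parabolic subgroups, $U_\gamma$ for the root subgroups, and $s_\gamma$ for representatives of reflections.

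**Definition 2.1.** A *$p$-datum* $(\Xi,S_0,\Sigma,\delta)$ consists of

* a subspace $\Xi\subseteq X(T)\otimes\mathbb Q$;
* a set $S_0\subseteq S$ whose coroots vanish on $\Xi$;
* a finite set $\Sigma\subset\Xi$;
* an unordered pair of linear forms $\delta_\alpha^\pm$ on $\Xi$ for each $\alpha$ in $S_1:=S\cap(\Sigma\cup\frac12\Sigma)$.

They are subject to the following axioms.

**(A0)** Each $\sigma\in\Sigma$ appears in Table 1, with the indicated intersection of $S_0$ and its support. Distinct $\sigma,\tau\in\Sigma$ satisfy $(\sigma,\tau)\leqslant0$.

**(A1)** $\delta_\alpha^++\delta_\alpha^-=\alpha^\vee|_\Xi$ and $\delta^\pm_\alpha(\alpha)=1$. Moreover, $\delta_\alpha^+=\delta_\alpha^-$ if and only if $2\alpha\in\Sigma$.

**(A2)** Let $\alpha\in S_1$ and $\sigma\in\Sigma\setminus\mathbb Q\alpha$. Either both $\delta_\alpha^\pm(\sigma)$ are non-positive *integers*, or $\sigma=\beta\in S$ and $\delta_\alpha^\varepsilon=q\delta_\beta^{\varepsilon'}$ for some signs $\varepsilon,\varepsilon'$ and some $q\in p^{\mathbb Z}$.

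**(A3)** If $\alpha+q\alpha'\in\Sigma$ with $\alpha,\alpha'\in S$ orthogonal, then $\alpha'^\vee=q\alpha^\vee$ on $\Xi$.

By (A0), $\Sigma$ is linearly independent. The new condition is the integrality in (A2). For $\mathrm{SL}(3)$ and $\Sigma=\{\alpha,\beta\}$, the pair $\delta^\pm_\alpha(\beta)$ may be $(q,-1-q)$, as in the example of the introduction. It may not be $(-1/p,-1+1/p)$.

### 2.2. The datum of a spherical subgroup

Let $H$ be connected and spherical. After conjugation, $BH$ is open in $G$. Its stabilizer under left translation is a parabolic subgroup $P=LR_u(P)$, and $S_0$ is the set of simple roots of $L$.

Let $\Lambda$ be the lattice of those $\chi\in X(T)$ for which there is $f_\chi\in k(G)$ with $f_\chi(b^{-1}gh)=\chi(b)f_\chi(g)$ and $f_\chi(1)=1$. Put $\Xi=\Lambda\otimes\mathbb Q$.

The components $D$ of $G\setminus BH$ are the *colors*. Each is defined by a $B\times H$-eigenfunction $\varphi_D$ with $\varphi_D(1)=1$, which we take to be independent of the torus factor of $G$. Put $\delta_D(\chi)=\operatorname{ord}_Df_\chi$.

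The $G$-invariant valuations of $k(G/H)$ form a cone $\mathcal V\subseteq\Xi^*$. The *spherical roots* are generators of the extremal rays of the dual cone of $-\mathcal V$. We use the following results.

**(K1)** ([Kn2, Satz 2.10], cf. [KR1, Thm. 4.1]) The group $H\cap R_u(P)$ is finite, and the image of $H\cap P$ in $L$ has the same identity component as the common kernel of $\Lambda$. Hence $BH=R_u(P)TH$ and
$$\dim H=\dim G-\dim R_u(P)-\dim\Xi .$$

**(K2)** ([Kn3, §§2, 4, 5, 7 and Prop. 6.5]) For $\alpha\in S\setminus S_0$, the set $P_\alpha\setminus BH$ consists of one or two cosets $Bg$, which we call the *points of $\alpha$*. There are two exactly if $\alpha$ is proportional to a spherical root. Each point lies in a unique color $D$, which is said to be *moved* by $\alpha$, and every color arises so. The order of $\varphi_D|_{P_\alpha}$ at the point is a power $q_{D,\alpha}$ of $p$.

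If $\alpha$ has one point, the order of $f_\chi|_{P_\alpha}$ there is $\langle\chi,\alpha^\vee\rangle$. If it has two, we denote the orders by $\delta_\alpha^\pm(\chi)$. They satisfy the two equations in (A1). The two points lie in different colors exactly if $\alpha\in\Lambda[1/p]$, and otherwise $\delta_\alpha^+=\delta_\alpha^-$. The forms $\delta_\alpha^\pm$ are non-positive on all spherical roots which are not proportional to simple roots.

Distinct simple roots $\alpha,\beta$ move a common color precisely in the following cases.

* They are orthogonal and some $\alpha+q\beta$, $q\in p^{\mathbb Z}$, is proportional to a spherical root. Then each has one point, and $\beta^\vee=q\alpha^\vee$ on $\Xi$.
* Both have two points, and $\delta_\alpha^\varepsilon(\beta)>0$ for some $\varepsilon$. The common color is the one belonging to $\delta_\alpha^\varepsilon$.

**(K3)** ([Kn4, §2, Thm. 4.5, §7]) The spherical roots can be chosen in $\Lambda[1/p]$ so that (A0) holds. Every connected spherical subgroup with $\dim\Xi=1$ is conjugate to one defined over the algebraic closure of the prime field.

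This choice is unique except on the ray of a simple root, where we choose between $\alpha$ and $2\alpha$ according to (A1). This defines $\Sigma$, and $(\Xi,S_0,\Sigma,\delta)$ is the *datum of $H$*. Whenever the forms $\delta^\pm_\alpha$ are restricted or extended below, this choice is tacitly adjusted.

**(K4)** ([Kn1, Thm. 4.4]) Connected subgroups $H_1\supseteq H$ correspond bijectively, preserving inclusions, to pairs $(C,\mathcal D)$. Here $\mathcal D$ is a set of colors, and $C\subseteq\Xi^*$ is a subspace generated as a cone by the $\delta_D$, $D\in\mathcal D$, and elements of $\mathcal V$. The weight space of $H_1$ is $C^\perp$, its valuation cone is the image of $\mathcal V$, and its colors are those outside $\mathcal D$.

**Lemma 2.2.** *The datum of $H$ determines $\Lambda[1/p]$, the distribution of the points among the colors, the ratios $q_{D,\alpha}/q_{D,\beta}$, and each $\delta_D$ up to a power of $p$.*

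*Proof.* We claim that $\Lambda[1/p]$ consists of the $\chi\in\Xi\cap X(T)[1/p]$ with all $\delta^\pm_\alpha(\chi)\in\mathbb Z[1/p]$. Given such a $\chi$, multiply it by a power of $p$ so that $\chi\in X(T)$ and all $\delta_D(\chi)\in\mathbb Z$. Then $\prod\varphi_D^{\delta_D(\chi)}$, times a character of $G$, has weight $\chi$. A power of this function is $H$-invariant, so the function itself is, as $H$ is connected. The converse is clear. The remaining assertions follow from (K2). ∎

By this lemma, the classification in characteristic zero gives the following.

**(K5)** ([Lo], [BP]) For $p=0$, connected spherical subgroups with the same datum are conjugate, and every $0$-datum with $\Xi=\mathbb Q\Sigma$ occurs.

Indeed, such a $0$-datum is a spherical system in the sense of [BP], whose set $\mathbf A$ is the set of linear forms $\delta_\alpha^\pm$ with $\alpha\in S\cap\Sigma$. One takes the identity component of the corresponding wonderful subgroup.

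### 2.3. A sphericity criterion

Let $K$ be an algebraic closure of $k((t))$ or, if $p>0$, of the fraction field of the Witt vectors of $k$. It has a $\mathbb Q$-valued valuation $\operatorname{val}$, with ring $\mathcal O$ and residue field $k$. *Integral* means defined over $\mathcal O$.

For dominant $\lambda$, let $H^0(\lambda)$ be the space of $f\in k[G]$ with $f(b^{-1}g)=\lambda(b)f(g)$. Let $Z_\lambda\subset H^0(\lambda)$ be given by $f(1)=1$. The group $B$ acts on $Z_\lambda$ by $(b*f)(g)=f(b^{-1}gb)$.

Under $T$ we have a decomposition $f=\sum_{\tau\in\mathbb NS}f[\tau]$. Put $\operatorname{supp}f=\{\tau: f[\tau]\ne0\}$ and $f[\mathcal F]=\sum_{\tau\in\mathcal F}f[\tau]$. For $f\in Z_\lambda$, the component $f[0]$ is the function $e_\lambda$ which equals $1$ on $R_u(B^-)$.

Let $P\supseteq B$ be the parabolic subgroup whose simple roots are those orthogonal to $\lambda$. Call $f\in Z_\lambda$ *normalized* if $f(s_\gamma)=0$ for all roots $\gamma$ of $R_u(P)$. The normalized elements form a $T$-stable affine subspace $Y_\lambda$. The next lemma is a form of Knop's local structure theorem [Kn2, §1].

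**Lemma 2.3.** *The morphism $R_u(P)\times Y_\lambda\to Z_\lambda$, $(u,f)\mapsto u*f$, is finite and surjective over $\mathbb Z$. The only point over $e_\lambda$ is $(1,e_\lambda)$.*

*Proof.* Evaluation at $s_\gamma$ is the coordinate of the extreme weight $\langle\lambda,\gamma^\vee\rangle\gamma$. So source and target are affine spaces of equal dimension.

Over any algebraically closed field, the set of $u$ with $u*e_\lambda\in Y_\lambda$ is closed and $T$-stable. If it were larger than $\{1\}$, it would contain a one-dimensional $T$-orbit, and hence some $U_\gamma$. But $(u*e_\lambda)(s_\gamma)\ne0$ for $1\ne u\in U_\gamma$. This proves the second assertion. A regular dominant cocharacter contracts both spaces, so the first follows from the graded Nakayama lemma. ∎

In particular, $R_u(P)$ acts on $Z_\lambda$ with finite stabilizers. Over $K$, finiteness gives:
$$\text{if }u*f\text{ is integral and }f\text{ is normalized or integral, then }u\text{ and }f\text{ are integral.}\tag{2.1}$$

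The lattice $\mathcal O[G]$ defines the *Gauss valuation* of $K(G)$. It is non-positive on regular functions with value $1$ at the identity. Hence the factors $\varphi$ of an integral $f\in Z_\lambda$, scaled so that $\varphi(1)=1$, are integral. Applying this to $\nu(t)*f$ for cocharacters $\nu$, we see that $\operatorname{supp}\varphi$ always lies in the cone spanned by $\operatorname{supp}f$.

An *equation* of a connected spherical subgroup $H$ is an $f\in Z_\lambda$ with $\{f\ne0\}=BH$. An example is $\prod_D\varphi_D$. For an equation, the two meanings of $P$ agree.

**Lemma 2.4.** *Let $f\in Z_\lambda$, and let $H$ be a connected subgroup fixing the line $kf$ under right translation. Let $\Xi$ be spanned by the weights of some $H$-invariant $B$-eigenfunctions without zeros or poles on $\{f\ne0\}$. Then*
$$\dim H\leqslant\dim G-\dim R_u(P)-\dim\Xi .$$
*If equality holds, then $H$ is spherical, with equation $f$ and weight space $\Xi$.*

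*Proof.* The functions in question are products of characters of $G$ and powers of factors of $f$. So they are $P$-eigenfunctions. Let $L_0\subseteq L$ be the identity component of the common kernel of their weights.

If $f(g)\neq0$, then $(P\cap gHg^{-1})^0$ maps to $L_0$, with finite kernel by Lemma 2.3. Hence
$$\dim PgH\geqslant\dim H+\dim R_u(P)+\dim\Xi .$$
This gives the inequality. If equality holds, all these double cosets are open, so $\{f\ne0\}=PH$. Moreover, $(P\cap H)^0$ then maps onto $L_0\supseteq[L,L]$. Thus $PH=BH$, and all weights of $G/H$ vanish on $T\cap L_0$. ∎

By (K1), a connected spherical subgroup with equation $f$ is therefore the largest connected subgroup fixing $kf$ and all $f_\chi$.

### 2.4. Deformation of spherical subgroups

Let $H\subseteq G_K$ be connected and spherical, with normalized equation $f$. Every $g\in G(K)$ has the form
$$g=g_0ah,\qquad g_0\in G(\mathcal O),\quad a\in T(K),\quad h\in H,\quad a*f\text{ integral}.\tag{2.2}$$
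Indeed, multiply $g$ on the left by an element of $G(\mathcal O)$ with general reduction. Then $\operatorname{val}f(g)$ is the Gauss valuation of $f(\,\cdot\,g)$. So $g=uah$ with $u\in R_u(P)$ and $ua*f$ integral, and (2.1) applies.

Put $\nu_a(\chi)=\operatorname{val}\chi(a)$. Then $a*f$ is integral exactly if $\nu_a$ lies in the polyhedron
$$\mathcal P=\{\nu:\ \operatorname{val}f[\tau]+\nu(\tau)\geqslant0\text{ for all }\tau\in\operatorname{supp}f\}.$$

Suppose that $H$ is defined over $k\subset K$. For $g\in G(K)$ and $\varphi\in k(G/H)$, let $v_g(\varphi)$ be the Gauss valuation of $\varphi(\,\cdot\,g)$. Then $v_g\in\mathcal V$. Up to scaling, all of $\mathcal V$ arises so: take a formal curve transversal to the boundary orbit of an elementary embedding. This is the method of Luna and Vust [LV].

**Lemma 2.5.** *Let $f$ be an equation of $H\subseteq G$.*

1. *If $f$ is normalized, then $\operatorname{supp}f$ and $\Sigma$ span the same cone. Moreover, $\mathcal V$ consists of the $v_a=-\nu_a|_\Xi$ with $a*f$ integral.*
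2. *Let $\mathcal C\supseteq\operatorname{supp}f$ be a pointed rational polyhedral cone, and write $f=u*f'$ with $f'$ normalized. Then $\Sigma\subset\mathcal C$, and $u$ lies in the group $U_{\mathcal C}$ generated by the $U_\gamma\subseteq R_u(P)$ with $\gamma\in\mathcal C$. A face $\mathcal F$ of $\mathcal C$ is disjoint from $\Sigma$ if and only if $f[\mathcal F]\in R_u(P)*e_\lambda$.*

*Proof.* (1) The subtorus of $T$ annihilated by $\Xi$ lies in $R_u(P)H$ by (K1). By Lemma 2.3 it moves $f$ within a finite set, so it fixes $f$. Thus $\operatorname{supp}f\subset\Xi$.

In (2.2) we have $v_g=v_a$. Also $v_a(f_\chi)=-\nu_a(\chi)$, since all factors of $a*f$ have Gauss valuation $0$. Hence $-\mathcal V$ is the dual cone of $\operatorname{supp}f$.

(2) For a cocharacter $\nu$ which is non-negative on $\mathcal C$, the function $\nu(t)*f$ is integral. By (2.1), so are $\nu(t)u\nu(t)^{-1}$ and $\nu(t)*f'$. This proves the first two claims. If $\nu$ cuts out $\mathcal F$, setting $t=0$ gives $f[\mathcal F]\in R_u(P)*f'[\mathcal F]$. Now use (1) and Lemma 2.3. ∎

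**Corollary 2.6.** *The group $N_G(H)^0$ is the connected stabilizer of $kf$, and $N_G(H)^0/H$ is a torus. The datum of $N_G(H)^0$ is the restriction of that of $H$ to $\mathbb Q\Sigma$.*

*Proof.* We may take $f$ normalized. The connected stabilizer of $kf$ contains $N_G(H)^0$, since the latter preserves $BH$. It acts on the $f_\chi$ by characters, whose connected common kernel is $H$. It has the equation $f$ and contains the subtorus of $T$ annihilated by $\Sigma$. Now apply Lemma 2.5(1). ∎

The *reduction* of a subgroup $H\subseteq G_K$ is the identity component of the image of $H\cap G(\mathcal O)$ in $G$. It has the same dimension as $H$, by flatness of the closure of $H$.

**Proposition 2.7.** *Let $H\subseteq G_K$ be connected and spherical, with datum $(\Xi,S_0,\Sigma,\delta)$. The reduction of any conjugate $gHg^{-1}$ is spherical. Its datum is obtained by replacing $\Sigma$ with a subset $\Sigma'$ and keeping the corresponding $\delta_\alpha^\pm$. Every subset occurs, and $\Sigma'$ determines the reduction up to conjugacy. If $H$ is defined over $k$, then $\Sigma'=\Sigma\cap v_g^\perp$.*

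*Proof.* Let $f$ be a normalized equation. By (2.2) we may take $g=a$ with $\nu_a\in\mathcal P$. By Lemma 2.4, the reduction is spherical with the same $\Xi$ and $S_0$, and the reduction of $a*f$ is a normalized equation for it. The support of this equation consists of those $\tau$ whose inequality is an equality at $\nu_a$. By Lemma 2.5, the spherical roots of the reduction are the inner normals of the facets of $\mathcal P$ through $\nu_a$. By (K3), they have pairwise non-positive scalar products.

We claim that $\mathcal P$ is a translated cone. The argument is the classical one for acute-angled polyhedra, cf. [Co]. Work modulo the lineality space of $\mathcal P$. All normals lie in an open half-space, so those at a vertex are linearly independent.

Suppose that there is a bounded edge, with normals $\sigma_2,\dots,\sigma_r$ along it and further normals $\sigma_1,\sigma_1'$ at its two ends. For some $c>0$, the vector $\sigma_1+c\sigma_1'$ lies in the span of $\sigma_2,\dots,\sigma_r$. It has non-positive scalar product with each of them. As the inverse of their Gram matrix has non-negative entries, it is a non-positive combination of them. This is impossible in an open half-space, and the claim follows.

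Thus $\mathcal P$ is a translate of its recession cone, which is the dual cone of $\Sigma$. Its faces correspond to the subsets $\Sigma'$. Conjugate $H$ so that $0$ lies in the minimal face. Up to the action of $T$, the reductions of the $a*\varphi_D$ are then those of the $\varphi_D[\mathbb Q_{\geqslant0}\Sigma']$. They determine the reduced subgroup.

Finally, let $\alpha$ be proportional to an element of $\Sigma'$. One point of $\alpha$ is $Bs_\alpha$, and we give it the sign $-$. In a coordinate $x$ on $U_{-\alpha}$ we have $a*f=(1+cx)^j$ and $a*f_\chi=(1+cx)^{\delta_\alpha^+(\chi)}$, with $c\in\mathcal O$. The reduction also has two points, so $c$ is a unit. Hence $\delta_\alpha^\pm$ is unchanged. The last assertion follows from $v_a=-\nu_a|_\Xi$. ∎

## 3. Soundness of the axioms

From now on $p>0$.

**Proposition 3.1.** *Every $p$-datum is the datum of a connected spherical subgroup.*

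### 3.1. Reduction to the case $\Xi=\mathbb Q\Sigma$

The restriction of a $p$-datum to $\mathbb Q\Sigma$ is a $p$-datum. Indeed, if $\delta_\alpha^\pm$ become equal, then $\alpha$ does not take part in the second alternative of (A2), so it may be doubled.

Suppose that $H_0$ realizes the restricted datum. By (A2) and the proof of Lemma 2.2, every simple root in the original set $\Sigma$ moves two colors of $H_0$.

For $\chi$ in a suitable lattice spanning $\Xi$, choose $f_\chi=\prod\varphi_D^{n_D}$ with order $\delta_\alpha^\pm(\chi)$ or $\langle\chi,\alpha^\vee\rangle$ at the points of each $\alpha$. By (K2), (A2) and (A3), these requirements agree for points in the same color. After multiplication by a character of $G$, the weight of $f_\chi$ is $\chi$.

The group $H_0$ acts on $f_\chi$ by a character, which is trivial for $\chi\in\mathbb Q\Sigma$. So the connected common kernel $H$ of these characters has codimension at most $\dim\Xi-|\Sigma|$. By Lemmas 2.4 and 2.5, $H$ has the given datum.

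We may therefore assume that $\Xi=\mathbb Q\Sigma$ and that $G$ is semisimple.

### 3.2. Unfolding a datum

Let $z$ be a variable. Call $\sigma\in\Sigma$ *twisted* if $\sigma=\alpha+p^a\alpha'$ with $\alpha\perp\alpha'$ and $a>0$. Put $\sigma_z=\alpha+z^a\alpha'$ in this case, and $\sigma_z=\sigma$ otherwise.

For $\alpha\in S_1$ and $\sigma\in\Sigma$ we define $d_\alpha^\pm(\sigma)\in\mathbb Z[z^{\pm1}]$. If $\sigma=\beta\neq\alpha$ is simple and $\delta_\alpha^\varepsilon(\beta)=p^a$, put
$$d_\alpha^\varepsilon(\beta)=z^a,\qquad d_\alpha^{-\varepsilon}(\beta)=\langle\beta,\alpha^\vee\rangle-z^a .$$
In all other cases let $d_\alpha^\pm(\sigma)$ be the integer $\delta_\alpha^\pm(\sigma)$. Setting $z=p$ recovers the datum.

**Lemma 3.2.** *The following hold for all $\sigma\in\Sigma$.*

1. *$d_\alpha^+(\sigma)+d_\alpha^-(\sigma)=\langle\sigma_z,\alpha^\vee\rangle$.*
2. *If $\delta_\alpha^\varepsilon=p^a\delta_\beta^{\varepsilon'}$ with $\alpha\ne\beta$, then $d_\alpha^\varepsilon(\sigma)=z^ad_\beta^{\varepsilon'}(\sigma)$.*
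3. *If $\alpha+p^a\alpha'\in\Sigma$ with $\alpha\perp\alpha'$, then $\langle\sigma_z,\alpha'^\vee\rangle=z^a\langle\sigma_z,\alpha^\vee\rangle$.*

*Proof.* (1) Only a twisted $\sigma=\beta+q\beta'$ needs attention. By (A3), $\langle\alpha,\beta'^\vee\rangle=q\langle\alpha,\beta^\vee\rangle$ with $q\geqslant3$. In a Dynkin diagram this forces both numbers to vanish. Then both sides of (1) are zero, by (A2).

In (2) and (3), each side is a Laurent polynomial whose coefficients are integers of one sign, and the two sides agree at $z=p$. By uniqueness of expansions to base $p$, they are equal if all coefficients have absolute value less than $p$.

Table 1 shows that $|\langle\sigma,\alpha^\vee\rangle|\leqslant3$ for untwisted $\sigma\notin2S$ and all $\alpha\in S$. Outside type $\mathsf G_2$, equality requires the value $-3$ and one of the following:

* **(a)** $\sigma=\alpha_1+2\alpha_2+3\alpha_3$ and $\alpha=\alpha_4$ in $\mathsf F_4$;
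* **(b)** $\sigma=\gamma+\gamma'$ with $\gamma\perp\gamma'$, and $\alpha$ is joined to both.

(2) Here $\alpha,\beta\in\Sigma$. If $\sigma=2\gamma$, then $\langle\alpha,\gamma^\vee\rangle$ is even by (A2), so $|\langle\sigma,\alpha^\vee\rangle|\leqslant2$. The same holds for $\beta$. Hence all coefficients have absolute value at most $4$, which settles $p\geqslant5$.

Let $p=3$. By symmetry it suffices to exclude a coefficient $-3$ in $d_\alpha^\varepsilon(\sigma)$. In cases (a) and (b) we would have $\delta_\beta^{\varepsilon'}(\sigma)\neq0$, and so $\langle\sigma,\beta^\vee\rangle<0$. This is impossible in (a). In (b), axiom (A3) would join $\beta$ to both $\gamma$ and $\gamma'$, giving a cycle in the Dynkin diagram.

The remaining case is, after relabeling signs,
$$\sigma=\gamma\in S,\qquad\langle\gamma,\alpha^\vee\rangle=-2,\qquad\delta_\alpha^+=\delta_\gamma^+,\qquad\delta_\alpha^-=q\delta_\beta^+ .$$
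Then $\beta\ne\gamma$, and both $\delta_\beta^+(\gamma)=-3/q$ and $\delta_\gamma^+(\beta)=\langle\beta,\alpha^\vee\rangle-q$ are negative. By (A2), the numbers $\delta_\beta^-(\gamma)$ and $\delta_\gamma^-(\beta)$ are either both non-positive or have product $1$. According as $\beta$ is joined to $\alpha$, to $\gamma$, or to neither, they are
$$(3/q,\ q+1),\qquad(3/q-1,\ q-1),\qquad(3/q,\ q).$$
Each is impossible for $q\in3^{\mathbb Z}$.

(3) If $\sigma$ is twisted, the coefficients are Cartan integers, which are small enough by $(*)$. If $\sigma$ is untwisted, we must show that $a=0$ or that both sides vanish. Otherwise $p$ divides the non-zero integer $\langle\sigma,\alpha'^\vee\rangle$. By $(*)$ this excludes $\sigma\in2S$. So $p^a=3$, $\langle\sigma,\alpha'^\vee\rangle=-3$ and $\langle\sigma,\alpha^\vee\rangle=-1$.

In case (a), no simple coroot takes the value $-1$ on $\sigma$. In case (b), $\alpha$ is joined to exactly one of $\gamma,\gamma'$. But (A3) for $\sigma$, evaluated on $\alpha+3\alpha'$, gives $\langle\alpha,\gamma^\vee\rangle\equiv\langle\alpha,\gamma'^\vee\rangle \pmod 3$. This is a contradiction. ∎

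Let $e\geqslant1$ bound the absolute values of all exponents of $z$ above. Put $m=4e$ and choose $n>m\dim G$. Let $\tilde G=G^n$, with factors indexed by $\mathbb Z/n$ and simple roots $\alpha^{(i)}$. Reading $z^i\alpha$ as $\alpha^{(i)}$, define
$$\sigma^{(j)}=z^j\sigma_z,\qquad\delta^\pm_{\alpha^{(i)}}(\sigma^{(j)})=\text{the coefficient of }z^{i-j}\text{ in }d_\alpha^\pm(\sigma).$$
Exponents are read modulo $n$. Let $\tilde\Sigma$ be the set of all $\sigma^{(j)}$.

Distinct elements of $\tilde\Sigma$ have non-positive scalar product. This is clear if both come from untwisted roots. If $\sigma=\alpha+q\alpha'$ is twisted, then by Lemma 3.2(3) the product $(\sigma^{(i)},\tau^{(j)})$ has the sign of the coefficient of $z^{i-j}$ in $\langle\tau_z,\alpha^\vee\rangle$. For $\tau\ne\sigma$ all these coefficients are non-positive, by (A0) and (A3). For $\tau=\sigma$ the polynomial is constant.

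So $\tilde\Sigma$ is linearly independent. The three parts of Lemma 3.2 now give (A1), (A2) and (A3) with $q=1$. Thus $(\mathbb Q\tilde\Sigma,\,S_0\times\mathbb Z/n,\,\tilde\Sigma,\,\delta)$ is a shift-invariant $0$-datum of $\tilde G$.

### 3.3. Folding a subgroup

By (K5) and Proposition 2.7, this $0$-datum belongs to a subgroup $\tilde H\subseteq\tilde G$ over $k$ which is a reduction from characteristic zero.

By (K2), the indices of the coordinates on which a given $\varphi_D$ depends differ pairwise by at most $e$. Moreover, $\varphi_D$ divides the reduction of the equation of a color in characteristic zero. So its weight takes values at most $2$ on the simple coroots.

Define the endomorphism $\Phi$ of $\tilde G$ by $\Phi(g)_i=F(g_{i-1})$. Let $\mathcal C$ be the cone spanned by $\tilde\Sigma$, and put $\tilde f=\prod_D\varphi_D$.

**Lemma 3.3.** *After conjugation, $\Phi(\tilde H)=\tilde H$ and $\operatorname{supp}\tilde f\subset\mathcal C$.*

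*Proof.* Start with $\tilde f$ normalized. The Frobenius automorphism of $k$ lifts to an automorphism of the valued field $K$ of characteristic zero. So $\tilde H$ and $\Phi(\tilde H)$ are reductions of subgroups with the same datum. By (K5) and Proposition 2.7 they are conjugate. By (K1), $\Phi(\tilde H)=b\tilde Hb^{-1}$ with $b\in R_u(\tilde P)\tilde T$.

The function $b*\tilde f$ arises from $\tilde f$ by shifting the coordinates and applying Frobenius to the coefficients. So it is supported in $\mathcal C$, and Lemma 2.5(2) gives $b\in U_{\mathcal C}\tilde T$. This group is connected and $\Phi$-stable. By the Lang–Steinberg theorem it contains an element $c$ with $b=\Phi(c)^{-1}c$. Replace $\tilde H$ by $c\tilde Hc^{-1}$. ∎

Let $A_j\subseteq G^{j+1}$ be the image of $\tilde H$ in the coordinates $0,\dots,j$. Define
$$\iota:G\to G^{m+1},\quad g\mapsto(g,Fg,\dots,F^mg),\qquad H:=\iota^{-1}(A_m)^0 .$$
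We show that $H$ has the required datum. The dimension count below is modeled on the growth of Zariski closures of difference algebraic groups [Wi]. For the passage from difference equations to Frobenius equations, compare [Hr].

**Lemma 3.4.** *We have $\dim H\geqslant d:=\dim G-\dim R_u(P)-|\Sigma|$, where $P$ belongs to $S_0$.*

*Proof.* Let $E_j=\{y\in G:(1,\dots,1,y)\in A_j\}$, so that $\dim E_j=\dim A_j-\dim A_{j-1}$. Since $\tilde H$ is $\Phi$-stable, its image in the coordinates $1,\dots,j$ is $F(A_{j-1})$. Hence $E_j\subseteq F(E_{j-1})$, and $\dim E_j$ is non-increasing. By (K1),
$$nd=\dim\tilde H=\sum_{j=0}^{n-1}\dim E_j\leqslant m\dim G+n\dim E_m .$$
By the choice of $n$, this gives $\dim E_m\geqslant d$. Now $\iota(G)\cap A_m$ is the fiber over $1$ of the morphism
$$A_m\to F(A_{m-1}),\qquad(g_0,\dots,g_m)\mapsto F(g_0,\dots,g_{m-1})^{-1}(g_1,\dots,g_m).$$
So its dimension is at least $\dim E_m$. ∎

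The next lemma is a standard variant of Steinberg's tensor product theorem.

**Lemma 3.5.** *Let $\lambda_0,\dots,\lambda_m$ be dominant, with values less than $p$ on the simple coroots. Then $\iota^*$ is injective on $H^0(\lambda_0)\otimes\dots\otimes H^0(\lambda_m)$.*

*Proof.* By induction it suffices to show that multiplication $H^0(\lambda_0)\otimes k[G]^p\to k[G]$ is injective. Its kernel is stable under $\mathfrak u=\operatorname{Lie}R_u(B^-)$, which acts nilpotently and kills $p$-th powers.

If $\varphi\in H^0(\lambda_0)$ is killed by $\mathfrak u$, then $\varphi/e_{\lambda_0}$ is a $p$-th power in $k(B\backslash G)$ with poles of order less than $p$. So it is constant. A non-zero kernel would thus contain a non-zero element $e_{\lambda_0}\otimes\psi$, which is absurd. ∎

*Proof of Proposition 3.1.* Let $\mathcal D$ be the set of colors of $\tilde H$ whose equations involve only the coordinates $0,\dots,m$. Put $f=\prod_{D\in\mathcal D}\iota^*\varphi_D$. Then $f\in Z_\lambda$, where $\lambda$ is orthogonal to exactly the simple roots in $S_0$. The group $H$ fixes $kf$.

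*Sphericity.* Let $\sigma\in\Sigma$, and let $\chi=r\sigma^{(2e)}$ with $r>0$ be a weight of $\tilde G/\tilde H$. If $\delta_D(\chi)\neq0$, then $D$ is moved only by roots with index between $e$ and $3e$, so $D\in\mathcal D$. Hence $\iota^*f_\chi$ is defined, is $H$-invariant, and is a unit on $\{f\neq0\}$. Its weight is $rp^{2e}\sigma$. By Lemmas 3.4 and 2.4, $H$ is spherical with equation $f$ and weight space $\mathbb Q\Sigma$.

*Spherical roots.* For $D\in\mathcal D$, the support of $\varphi_D$ lies in the cone spanned by those $\sigma^{(i)}$ which involve only the indices $0,\dots,m$. For these, $\iota^*\sigma^{(i)}=p^i\sigma$. Thus $\operatorname{supp}f\subset\mathbb Q_{\geqslant0}\Sigma$. By Lemma 2.5(2), it remains to exclude that $f[\rho]=u*e_\lambda$ for some ray $\rho=\mathbb Q_{\geqslant0}\sigma$ and some $u\in R_u(P)$.

Assume this, and let $\mathcal F$ be the face of $\mathcal C$ spanned by all $\sigma^{(i)}$. Then $f[\rho]$ is the product of the functions $\iota^*(\varphi_D[\mathcal F])$, $D\in\mathcal D$. All factors of $e_\lambda$ have the form $e_\mu$. So Lemma 3.5 gives
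$$\varphi_D[\mathcal F]=\iota(u)*\varphi_D[0]\qquad\text{for all }D\in\mathcal D .$$

Let $\mathcal F'$ be the face of $\mathcal F$ consisting of the weights which involve only the indices $2e,\dots,3e$. Let $u'\in\tilde G$ agree with $\iota(u)$ in these coordinates and be $1$ in the others. Then $\varphi_D[\mathcal F']=u'*\varphi_D[0]$ for $D\in\mathcal D$. The same holds for $D\notin\mathcal D$, since then $\varphi_D$ involves none of these coordinates. Hence $\tilde f[\mathcal F']=u'*\tilde f[0]$. As $\sigma^{(2e)}\in\mathcal F'$, this contradicts Lemma 2.5(2) for $\tilde H$.

*The forms $\delta_\alpha^\pm$.* Let $\alpha\in S_1$, and let $y_i^\pm\in B\backslash P_\alpha$ be the points of $\alpha^{(i)}$. By $\Phi$-stability, $y_i^\pm=F^i(y_0^\pm)$ for $0\leqslant i\leqslant m$. If $\delta_\alpha^+=\delta_\alpha^-$, we choose the signs so that this holds.

No color is moved by two different roots $\alpha^{(i)}$. So the divisor of $f_\chi$ on $\prod_iB\backslash P_\alpha$ is the sum of the pull-backs of the points $y_i^\pm$, with multiplicities $\delta^\pm_{\alpha^{(i)}}(\chi)$. For $\chi=r\sigma^{(2e)}$, the order of $\iota^*f_\chi$ at $y_0^\pm$ is therefore
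$$\sum_{i=0}^mp^i\,\delta^\pm_{\alpha^{(i)}}(\chi)=rp^{2e}\,d_\alpha^\pm(\sigma)\big|_{z=p}=\delta_\alpha^\pm(rp^{2e}\sigma).$$
Thus $H$ has the given datum. ∎

## 4. Completeness of the axioms

**Proposition 4.1.** *The datum of a connected spherical subgroup $H$ is a $p$-datum.*

We use a standard fact about a torus $T'\subseteq H$. In any $H$-orbit, the orbits of $C_H(T')$ are open in the set of $T'$-fixed points. Consequently, if $Q\supseteq T'$ is parabolic and $QH$ is open in $G$, then
$$C_Q(T')\,C_H(T')\text{ is open in }C_G(T').\tag{4.1}$$

*Proof.* By (K2) and (K3), only the integrality in (A2) remains. Suppose that $\delta_\alpha^\pm(\sigma)\leqslant0$ and $a:=-\delta^+_\alpha(\sigma)\notin\mathbb Z$. Since $\sigma\in\Lambda[1/p]$, the denominator of $a$ is a power of $p$.

By Proposition 2.7 and Corollary 2.6, we may assume that $H=N_G(H)^0$, that $\Xi=\mathbb Q\alpha+\mathbb Q\sigma$, and that the spherical roots are proportional to $\alpha$ and $\sigma$. Let $f$ be a normalized equation. Put $\mu=\sigma+a\alpha$, so that $\delta_\alpha^+(\mu)=0$.

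*Step 1: a subspace $\Pi$ of dimension at most two which is spanned by roots and contains $\mu$ also contains $\alpha$.*

Otherwise, consider the root system in $\Pi+\mathbb Q\alpha$. It has rank at most three, and $\sigma$ lies in its root lattice. For a suitable basis of this root system, $\Pi$ is the kernel of a fundamental coweight $\eta$. Then $a=-\eta(\sigma)/\eta(\alpha)$, with $\eta(\sigma)\in\mathbb Z$. Here $|\eta(\alpha)|\leqslant2$, or $|\eta(\alpha)|\leqslant3$ in type $\mathsf G_2$. This contradicts $(*)$.

In particular, no root is trivial on $T':=(\ker\mu)^0$.

*Step 2: for some $g\in P_\alpha$, the torus $T'$ is a maximal torus of $B\cap H^+$, where $H^+=gHg^{-1}$.*

The group $(H\cap P_\alpha)^0$ acts on $B\backslash P_\alpha$ through a one-dimensional torus, fixing both points of $\alpha$. The kernel has the same identity component as $H\cap B$, which has rank $\operatorname{rk}G-2$ by (K1).

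Let $Bg$ be the point belonging to $\delta_\alpha^+$. Then $B\cap H^+$ has rank $\operatorname{rk}G-1$. For a suitable representative $g$, one of its maximal tori lies in $T$. For a multiple $\chi$ of $\mu$, the function $f_\chi|_{P_\alpha}$ is regular and non-zero at $g$. So $\chi$ vanishes on this torus, which is therefore $T'$.

*Step 3: the plane $\Xi$ contains a simple root $\beta\neq\alpha$.*

Let $\gamma\notin\Xi$ be a negative root, and let $M$ be the centralizer of $(T'\cap\ker\gamma)^0$. By Step 1, the only roots of $M$ are $\pm\gamma$. By (4.1), applied to $H^+$ and $P_\alpha$, the group $(H^+\cap M)^0$ is not contained in $TU_{-\gamma}$. It contains $T'$, which acts non-trivially on $U_\gamma$. Hence $U_\gamma\subseteq H^+$.

These subgroups $U_\gamma$ generate a group normalized by $U_{-\alpha}$. If $\alpha$ were the only simple root in $\Xi$, this group would be the unipotent radical of the parabolic subgroup opposite to $P_\alpha$. A conjugate of $H^+$ under the Levi subgroup of $P_\alpha$ would then have an equation supported in $\mathbb N\alpha$. This contradicts Lemma 2.5(2).

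*Step 4: semisimple rank two.*

Let $T_0\subseteq H$ be the subtorus of $T$ annihilated by $\Xi$. Then $G'=C_G(T_0)$ has the simple roots $\alpha,\beta$. By (4.1) and Lemma 2.4, $C_H(T_0)^0$ is spherical in $G'$, with weight space $\Xi$ and equation $f|_{G'}$. This equation is normalized and has the same support as $f$. So $\Sigma$ and $\delta$ are unchanged. Dividing by $T_0$, we may assume that $G$ is semisimple of rank two.

Since $2a\notin\mathbb Z$, we have $\delta_\alpha^+\neq\delta_\alpha^-$. So $\alpha$ moves two colors $D^\pm$. Their forms are non-positive on $\sigma$, and so is $\mathcal V$. By (K4), applied to $H_1=G$, there is a third color.

The character group of $H$ has rank equal to the number of colors minus two [Kn3, Prop. 2.1]. On the other hand, $C_G(T')=T$, so $H$ has rank one by Step 2. Hence $H$ is solvable and has exactly three colors.

Apply (K4) to a Borel subgroup $H_1\supseteq H$. It has two colors, only one of which is moved by $\alpha$. So $\mathcal D$ is $\{D^+\}$ or $\{D^-\}$, while $C=\Xi^*$. But all generators of $C$ are then non-positive on $\sigma$. This is the desired contradiction. ∎

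## 5. Conjugacy

**Proposition 5.1.** *Connected spherical subgroups $H,H'$ with the same datum are conjugate.*

As in the work of Luna [Lu] and Losev [Lo], we proceed along minimal inclusions. The tangent space arguments available in characteristic zero are replaced by a pencil of subgroups joining $H$ to $H'$. We need four lemmas.

**Lemma 5.2.** *Proposition 5.1 holds if neither $H$ nor $H'$ lies in a proper parabolic subgroup.*

*Proof.* By the Borel–Tits theorem both groups are reductive. Their connected centers are central in $G$, and they are determined by $\Xi$. So we may assume that $G$, $H$ and $H'$ are semisimple. For the same reason $N_G(H)^0$ is semisimple. By Corollary 2.6, $H=N_G(H)^0$ and $\Xi=\mathbb Q\Sigma$. The same holds for $H'$.

By [KR1] and [KR2, Thm. 1.1 and Rem. 4.4], both pairs are isogenous to spherical pairs defined over $\mathbb Z$. Under $(*)$, an isogeny of $G$ is composed of an automorphism and of powers of Frobenius on the simple factors.

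Applying such powers to both groups, we may assume that $H$ is defined over $\mathbb Z$. Up to conjugacy, $H'=\theta(H'')$, where $H''$ is defined over $\mathbb Z$ and $\theta$ acts on the $i$-th simple factor by $F^{n_i}$, $n_i\in\mathbb Z$. By Proposition 2.7, $H$ and $H''$ have the same data as their lifts, because their spherical roots span their weight spaces. In particular, all ratios $q_{D,\alpha}/q_{D,\beta}$ equal $1$ for $H$, $H'$ and $H''$.

If $\alpha$ and $\beta$ belong to the factors $i$ and $j$, then $\theta$ changes this ratio by $p^{\pm(n_i-n_j)}$. So no color of $H''$ is moved by roots from two factors with different exponents. By Corollary 2.6, $H''$ is a product along the partition of the factors according to the value of $n_i$. Since $F(H'')=H''$, we get $\theta(H'')=H''$.

Thus the lifts of $H$ and $H''$ have the same datum. Now (K5) and Proposition 2.7 apply. ∎

**Lemma 5.3.** *Let $K_0$ be an algebraic closure of $k(s)$. Every connected spherical subgroup of $G_{K_0}$ is conjugate to one defined over $k$.*

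*Proof.* Let $f$ be a normalized equation, and let $\rho$ be the ray of a spherical root. By Proposition 2.7 and Corollary 2.6, $f[\rho]$ is an equation of a subgroup with $\dim\Xi=1$. By (K3), it is conjugate under $TR_u(P)$ to an equation defined over $k$. The fibers over $k$-points in Lemma 2.3 consist of $k$-points. So already a $T$-conjugate of $f[\rho]$ is defined over $k$. Since $\Sigma$ is linearly independent, we may assume that all $f[\rho]$ are defined over $k$.

Choose any $k$-embedding $K_0\to K=\overline{k((t))}$. By the proof of Proposition 2.7, the facets of $\mathcal P$ are given by weights on the rays $\rho$. So they pass through $0$, and $f$ is integral. An element of $K_0$ which is integral under every such embedding lies in $k$. Thus $f$ and its factors are defined over $k$, and so is the subgroup. ∎

**Lemma 5.4.** *Let $BH$ be open, and let $H\subseteq R$, where $R\supseteq B^-$ is parabolic with simple roots $I$. Then $R_u(R)\subseteq H$ if and only if $\Sigma\subset\mathbb QI$.*

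*Proof.* An element of $Z_\lambda$ is right invariant under $R_u(R)$ exactly if it is supported in $\mathbb NI$. With Lemma 2.5, this proves one direction.

Conversely, let $\Sigma\subset\mathbb QI$. Let $f$ be an equation, and choose $u$ such that $u*f$ is normalized. All factors of $u*f$ are supported in $\mathbb NI$, so $R_u(R)\subseteq uHu^{-1}$. For $\alpha\notin I$ with fundamental weight $\omega$, the function $e_\omega$ divides $f$. Every non-zero element of $\operatorname{supp}(u*e_\omega)$ involves $\alpha$, so $u*e_\omega=e_\omega$. Hence $u\in R$, and $R_u(R)\subseteq H$. ∎

**Lemma 5.5.** *Let $H$ be spherical and a maximal connected subgroup of a connected group $H_1\subseteq G$. Assume $H_1=HN$, where $N=R_u(H_1)$. Then there are a non-trivial simple $H_1$-module $V$ and a cocycle $c:H_1\to V$ with $c(N)=V$ and $H=c^{-1}(0)^0$.*

*Proof.* First observe that a non-zero connected $H_1$-stable subgroup of a simple module is the whole module. Indeed, it contains a positive-dimensional group fixed by a maximal unipotent subgroup. So it contains the highest weight line and all its translates.

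The variety $H_1/H$ is affine, being homogeneous under $N$. Let $V^*$ be a simple submodule of $k[H_1/H]/k$. It defines an affine action $h\cdot y=hy+c(h)$ on $V$, with $c(H)=0$ and $c\ne0$. The restriction $c|_N$ is an equivariant homomorphism, so $c(N)=V$ by the observation. Maximality gives $H=c^{-1}(0)^0$.

If $V$ were trivial, $H$ would be normal in $H_1$ with unipotent quotient. This contradicts Corollary 2.6. ∎

*Proof of Proposition 5.1.* We use induction on $|\Sigma|$, for all $G$ simultaneously.

*Step 1: choice of overgroups.*

By Lemma 2.2 and (K4), there is a bijection between the connected overgroups of $H$ and those of $H'$ which preserves inclusions and data. The parabolic subgroups are those with weight space $0$. So we may assume that one parabolic subgroup $R\supseteq B^-$, with simple roots $I$, is minimal among those containing $H$, and also among those containing $H'$.

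Suppose that $\Sigma\subset\mathbb QI$. By Lemma 5.4, both groups contain $R_u(R)$. Their images in the Levi quotient have the same datum, and Lemma 5.2 applies.

Otherwise $H\ne HR_u(R)$. By Lemma 5.4, $HR_u(R)$ is the smallest connected overgroup of $H$ in $R$ whose spherical roots lie in $\mathbb QI$. So it corresponds to $H'R_u(R)$. Choose a minimal connected $H_1$ with $H\subsetneq H_1\subseteq HR_u(R)$, and let $H_1'$ correspond to it. Lemma 5.5 gives $(V,c)$ and $(V',c')$, with $\dim V=\dim V'$.

By Lemma 2.2, $H_1$ and $H_1'$ have equations with the same weight and the same orders at corresponding points. Replace $G$ by $G\times\mathbb G_m$, and the subgroups by the graphs of the characters by which they act on these equations. The data of $H$ and $H'$ remain equal, and $|\Sigma|$ is unchanged. Now $H_1$ and $H_1'$ have invariant equations. So each is the connected stabilizer of its functions $f_\chi$, where $\chi$ runs through a lattice spanning their common weight space $\Xi_1$.

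*Step 2: a common degeneration.*

If in one of $V,V'$ a highest weight vector does not have a dense orbit, we let this module be $V$. Choose a highest weight vector $y\in V$. Over $K=\overline{k((t))}$, choose $h\in N(K)$ with $c(h)=y/t$. Let $J\subseteq H_1$ be the reduction of $hHh^{-1}$, and put $w=v_h$.

The group $J$ fixes $y$ for the linear action. So, unlike $H$, it does not map onto $H_1/N$. Its reductive quotient is therefore smaller than that of $H$. By Proposition 2.7, its set of spherical roots $\Sigma\cap w^\perp$ is smaller than $\Sigma$.

We may assume that $H'$ has a normalized equation $f'$. By Lemma 2.5, for $H'$ we have $w=v_a$, where $a=\nu(t)$ for a rational cocharacter $\nu$ and $a*f'$ is integral. Since $w$ vanishes on $\Xi_1$, (K1) for $H_1'$ gives an element $h'=ua\in H_1'(K)$, with $u$ in the unipotent radical of the parabolic subgroup attached to $H_1'$. By (2.1), applied to an equation of $H_1'$, the element $u$ is integral. Hence $v_{h'}=w$.

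The reduction $J'\subseteq H_1'$ of $h'H'h'^{-1}$ therefore has the same datum as $J$. By induction we may conjugate so that $J'=J$ and $BJ$ is open. Then $H_1$ and $H_1'$ are the connected stabilizers of the same $J$-invariant functions $f_\chi$. So $H_1=H_1'$.

*Step 3: the highest weights $\kappa,\kappa'$ of $V,V'$ differ by a factor in $p^{\mathbb Z}$.*

Put $N_0=(N\cap H)^0$ and $N_0'=(N\cap H')^0$. These groups are normal in $H_1$, so both lie in $J$.

Suppose first that $H_1y$ is not dense in $V$. The group $J$ contains $C_H(y)^0$. If it also contained $N$, we would get
$$\dim J\geqslant\dim H-\dim H_1y+\dim V>\dim H ,$$
which is false. Hence $N_0N_0'\ne N$. By the observation in the proof of Lemma 5.5, $c(N_0')=0$ and $c'(N_0)=0$, so $N_0=N_0'$. A one-dimensional connected subgroup of $N/N_0$ which is stable under a Borel subgroup of $H_1$ then maps onto the highest weight lines of $V$ and $V'$. These maps are additive and equivariant, which gives the claim.

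Now suppose that highest weight vectors have dense orbits in both modules. Then $H_1$ is transitive on $\mathbb P(V)$ and on $\mathbb P(V')$. The vector $c'(h')$ is not integral, since $J$ is not conjugate to $H'$. So $J$ fixes its leading coefficient $y'\ne0$. By dimension,
$$J=C_{H_1}(y)^0=C_{H_1}(y')^0 .$$
Hence $\kappa$ and $\kappa'$ are proportional.

If $\dim V>1$, choose a simple coroot of $H_1/N$ which is non-zero on $\kappa$. By transitivity, all weights of $V$ and $V'$ are extreme. So the modules generated by the highest weight vectors under the corresponding $\mathrm{SL}(2)$ are two-dimensional. Their highest weights are therefore powers of $p$, and the claim follows.

Let $\dim V=1$. The group $c^{-1}(0)/H$ is a $p$-group, so a $p$-power of each $f_\chi$ descends to the affine line bundle $G\times^{H_1}V$. Taking degrees along the fibers gives a homomorphism $\deg:\Lambda[1/p]\to\mathbb Z[1/p]$, with $w=-\deg$. Likewise $w=-r\deg'$ for some $r>0$. The leading coefficient of $f_\chi$ is the $J$-invariant function of weight $\chi$, and $H_1$ acts on it by $\deg(\chi)\kappa$. Thus $\deg(\chi)\kappa=\deg'(\chi)\kappa'$, and so $\kappa'=r\kappa$.

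The group $B\cap H_1$ has an open orbit on the affine line $V$. It also has a non-constant eigenfunction there, because $w\ne0$. So it fixes a point. The coordinate vanishing at that point is an eigenfunction, and a $p$-power of it extends to a $B$-eigenfunction on $G\times^{H_1}V$. Hence $\deg$ is surjective, and so is $\deg'$. They have the same domain by Lemma 2.2. Therefore $r\in p^{\mathbb Z}$.

*Step 4: the pencil.*

By Step 3, after composing $c$ and $c'$ with Frobenius maps we may assume that $V=V'$. Over $K_0=\overline{k(s)}$ put
$$c_s=(1-s)c+sc',\qquad H_s=c_s^{-1}(0)^0 .$$
Then $\dim H_s\geqslant\dim H$. Under embeddings $K_0\to K$ with $s\mapsto t$ and $s\mapsto1-t$, the reductions of $H_s$ are contained in $H$ and $H'$ respectively. So they are equal to these groups. By semicontinuity of stabilizer dimensions, $H_s$ is spherical.

By Lemma 5.3, $H$ and $H'$ are reductions of conjugates of one subgroup defined over $k$. They have the same spherical roots, so they are conjugate by Proposition 2.7. ∎

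*Proof of Theorem 1.1.* The map is well defined by Proposition 4.1, surjective by Proposition 3.1, and injective by Proposition 5.1. ∎

*Proof of Corollary 1.2.* The groups $H$ and $F(H)$ have the same datum, so they are conjugate. Lang's theorem gives (1).

By Corollary 2.6, the subgroups in (2) are those with $\Xi=\mathbb Q\Sigma$. By Lemma 3.2 and the sign argument following it, substituting $z=\ell$ in $\sigma_z$ and $d_\alpha^\pm$ turns such a $p$-datum into an $\ell$-datum. Exchanging $p$ and $\ell$ gives the inverse map. ∎

## References

[BP] P. Bravi, G. Pezzini, *Primitive wonderful varieties*, Math. Z. 282 (2016), 1067–1096.

[Co] H. S. M. Coxeter, *Discrete groups generated by reflections*, Ann. of Math. 35 (1934), 588–621.

[CF] S. Cupit-Foutou, *Wonderful varieties: a geometrical realization*, arXiv:0907.2852.

[Hr] E. Hrushovski, *The elementary theory of the Frobenius automorphisms*, arXiv:math/0406514.

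[Kn1] F. Knop, *The Luna–Vust theory of spherical embeddings*, Proceedings of the Hyderabad Conference on Algebraic Groups, Manoj Prakashan, 1991, 225–249.

[Kn2] F. Knop, *Über Bewertungen, welche unter einer reduktiven Gruppe invariant sind*, Math. Ann. 295 (1993), 333–363.

[Kn3] F. Knop, *Localization of spherical varieties*, Algebra Number Theory 8 (2014), 703–728.

[Kn4] F. Knop, *Spherical roots of spherical varieties*, Ann. Inst. Fourier 64 (2014), 2503–2526.

[KR1] F. Knop, G. Röhrle, *Spherical subgroups in simple algebraic groups*, Compos. Math. 151 (2015), 1288–1308.

[KR2] F. Knop, G. Röhrle, *Spherical subgroups in reductive algebraic groups*, arXiv:2607.03864.

[Lo] I. Losev, *Uniqueness property for spherical homogeneous spaces*, Duke Math. J. 147 (2009), 315–343.

[Lu] D. Luna, *Variétés sphériques de type A*, Publ. Math. IHÉS 94 (2001), 161–226.

[LV] D. Luna, Th. Vust, *Plongements d'espaces homogènes*, Comment. Math. Helv. 58 (1983), 186–245.

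[Wi] M. Wibmer, *Finiteness properties of affine difference algebraic groups*, arXiv:1405.6603.

**Table 1.** Spherical roots under $(*)$, after [Kn4]. The numbering is Bourbaki's, and $\alpha_1$ is the middle vertex of $\mathsf D_3$.

| Support | $\sigma$ | Roots of the support lying in $S_0$ |
|---|---|---|
| $\mathsf A_1$ | $\alpha_1$ or $2\alpha_1$ | none |
| $\mathsf A_1\times\mathsf A_1$ | $\alpha+p^a\alpha'$, $a\geqslant0$ (only $\alpha+\alpha'$ if $p=0$) | none |
| $\mathsf A_n$, $n\geqslant2$ | $\alpha_1+\dots+\alpha_n$ | $\alpha_2,\dots,\alpha_{n-1}$ |
| $\mathsf B_n$, $n\geqslant2$ | $\alpha_1+\dots+\alpha_n$ | $\alpha_2,\dots,\alpha_{n-1}$ |
| $\mathsf B_n$, $n\geqslant2$ | $2\alpha_1+\dots+2\alpha_n$ | $\alpha_2,\dots,\alpha_n$ |
| $\mathsf B_3$ | $\alpha_1+2\alpha_2+3\alpha_3$ | $\alpha_1,\alpha_2$ |
| $\mathsf C_n$, $n\geqslant3$ | $\alpha_1+2\alpha_2+\dots+2\alpha_{n-1}+\alpha_n$ | $\alpha_3,\dots,\alpha_n$, with or without $\alpha_1$ |
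| $\mathsf D_n$, $n\geqslant3$ | $2\alpha_1+\dots+2\alpha_{n-2}+\alpha_{n-1}+\alpha_n$ | $\alpha_2,\dots,\alpha_n$ |
| $\mathsf F_4$ | $\alpha_1+2\alpha_2+3\alpha_3+2\alpha_4$ | $\alpha_1,\alpha_2,\alpha_3$ |
| $\mathsf G_2$ | $\alpha_1+\alpha_2$ | none |
| $\mathsf G_2$ | $4\alpha_1+2\alpha_2$ | $\alpha_2$ |
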